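# Lorentzian Ricci limit spaces are infinitesimally Minkowskian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measured Gromov–Hausdorff limits of globally hyperbolic Lorentzian manifolds, with bounded dimension and timelike Ricci curvature bounded below, are infinitesimally Minkowskian. Collapse and branching are allowed. The proof isolates a synthetic condition, *reciprocity*, which holds on smooth spacetimes, is stable, and implies infinitesimal Minkowskianity. We also show that some strengthening is necessary: the class of infinitesimally Minkowskian TCD spaces is not closed under convergence.

## 1. Introduction

Under a lower Ricci bound, infinitesimal Hilbertianity survives Gromov–Hausdorff limits [AGS2, GMS]. This is why RCD theory applies to Ricci limit spaces.

Beran, Braun, Calisti, Gigli, McCann, Ohanyan, Rott and Sämann [B+] introduced the Lorentzian counterpart, *infinitesimal Minkowskianity*. They proposed its combination with the timelike curvature-dimension condition TCD as the analogue of RCD. We address two questions. Is this class stable? Are limits of smooth spacetimes with a timelike Ricci bound infinitesimally Minkowskian?

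**Previous results.**

- Stability of the curvature condition alone, in weak form, is due to Cavalletti–Mondino [CM] and Braun [Br]. It was extended to other convergences by Mondino–Ryborz–Sämann [MRS] and Ketterer [Ke]. This condition also admits Finsler spacetimes [BO].
- Infinitesimal Minkowskianity is known for smooth metrics [B+] and for causally simple continuous metrics (Ryborz [Ry]). This covers limits already known to be manifolds with a continuous Lorentzian metric.
- Braun–Gigli–McCann–Vincini [BGMV] develop causal Sobolev spaces and gradient flows, and discuss the Riemannian stability theorem. I have seen only parts of that paper.
- The almost-splitting theorem of [G+] holds under sectional curvature bounds, but is shown there to fail under Ricci bounds.

I know of no previous result on either question for general limits. We answer the second positively (Theorem A) and the first negatively (Theorem C), and we give a stable replacement class (Theorem B).

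**Method.** We take a Lagrangian viewpoint, as in Ambrosio–Nobili–Renzi–Vitillaro [ANRV], which builds on [NRV]. The parallelogram law can be passed to a limit without convergence of heat flows, by following geodesic plans whose densities are controlled by curvature.

Their argument substitutes $(f\pm g)/2$ for $f,g$. This is impossible here, because causal functions form only a cone. We instead pass to the limit a symmetry between two geodesic plans, modelled on Gigli's criterion $df(\nabla g)=dg(\nabla f)$ [Gi]. The passage is a div–curl argument, related to Honda's [Ho]. The main work is to recover the parallelogram law for all causal functions from this symmetry.

## 2. Setting and results

### Spacetimes

A *spacetime* is a proper metric space $M$ with a Radon measure $m$, a closed partial order $\le$, and a continuous function $\tau:M^2\to[0,\infty)$. Write $x\ll y$ if $\tau(x,y)>0$, and use $I^\pm,J^\pm$ for futures and pasts with respect to $\ll,\le$. We require:

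- $\tau(x,y)=0$ unless $x\le y$, and $\tau(x,z)\ge\tau(x,y)+\tau(y,z)$ if $x\le y\le z$.
- $J^+(B)\cap J^-(B)$ is compact for compact $B$.
- Any $x\ll y$ are joined by a *segment*: a compact, connected, totally ordered set with endpoints $x,y$ on which $\tau$ is additive.

Segments may branch and may contain null pieces. Put $f_o=\tau(o,\cdot)$ and $M^+=\bigcup_o I^+(o)$.

We write $M_n\to M$ if these spacetimes are closed subsets of one proper metric space $Z$ and the following hold.

- **(C1)** $M_n\to M$ in the Kuratowski sense, and $m_n\to m$ in duality with $C_c(Z)$.
- **(C2)** If $x_n,y_n\in M_n$ converge to $x,y$ along a subsequence, then $\tau_n(x_n,y_n)\to\tau(x,y)$. If also $x_n\le y_n$, then $x\le y$.
- **(C3)** For bounded $B\subset Z$, the sets $J_n^+(B\cap M_n)\cap J_n^-(B\cap M_n)$ are uniformly bounded.

This is an extrinsic form of measured Lorentzian Gromov–Hausdorff convergence; compare [CM, MS, BS]. The $\tau_n$ need not be restrictions of a single function.

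### Subslopes

A function is *causal* if it preserves $\le$. A *test plan* is a probability measure on left-continuous causal paths $\gamma:[0,1]\to M$ whose time marginals are all at most $Cm$ for some $C$. The speed $|\dot\gamma_t|$ is the a.e. limit of both $\tau(\gamma_t,\gamma_{t+\delta})/\delta$ and $\tau(\gamma_{t-\delta},\gamma_t)/\delta$ [B+].

The *maximal weak subslope* $|dh|$ of a measurable causal function $h$ is the $m$-a.e. largest $G\ge0$ such that
$$(h\circ\gamma)'(t)\ge G(\gamma_t)|\dot\gamma_t|\quad\text{for a.e. }(\gamma,t),\text{ for every test plan.}$$
This is the pathwise form of the definition in [B+]. The spacetime is *infinitesimally Minkowskian* if, for all causal $h,g$,
$$2|d(h+g)|^2+2|dh|^2=|dg|^2+|d(2h+g)|^2\quad m\text{-a.e.}\tag{1}$$
We take causal functions to be real-valued. With the conventions of [B+], both sides of (1) are infinite where $h$ or $g$ is infinite, so by locality nothing is lost.

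### Curvature

Fix $N\ge1$ and $\kappa\ge0$. For compact $A\subset I^+(o)$ and $0<t<1$, set
$$A_t=\{x:\ f_o(x)=tf_o(y),\ \tau(x,y)=(1-t)f_o(y)\text{ for some }y\in A\}.$$
The only curvature assumption we use is
$$m(A_t)\ge t^Ne^{-\kappa(1-t)\max_Af_o}\,m(A)\quad\text{for all }o,A,t.\tag{MC}$$

Up to time reversal, (MC) follows from the timelike measure contraction property $\mathsf{TMCP}^e(-\kappa^2/N,N)$ of [CM], by Jensen's inequality and $\sinh(ta)/\sinh a\ge te^{-(1-t)a}$. In particular it holds on globally hyperbolic manifolds of dimension at most $N$ with $\mathrm{Ric}\ge-\kappa^2/N$ on unit timelike vectors [Mc, CM].

### Reciprocity

A *ray from $o$* is a closed totally ordered set $\sigma$ with least element $o$ such that $\sigma\cap J^-(y)$ is a segment for each $y\in\sigma$. It is order-homeomorphic to an interval. Let $b(\sigma)=\sup_\sigma f_o$. For $0<r<b(\sigma)$, let $\sigma(r)$ be the first point where $f_o=r$. The path $r\mapsto\sigma(r)$ is left-continuous.

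For locally bounded causal $h$, let $d_\sigma h$ be its Stieltjes measure on $\sigma$. It is the image of Lebesgue measure on $(h(o),\sup_\sigma h)$ under
$$c\mapsto y_c=\inf\{y\in\sigma:h(y)>c\}.$$

Closed sets carry the compact metrizable topology of Kuratowski convergence. Put $w(r)=r^{N-1}e^{\kappa r}$. A *polar flow at $o$* is a Borel measure $\Pi_o$ on rays from $o$ with $b>0$ such that, for Borel $\varphi\ge0$,
$$\int\!\!\int_0^{b(\sigma)}\varphi(\sigma(r))\,w(r)\,dr\,d\Pi_o(\sigma)=\int_{I^+(o)}\varphi\,dm.\tag{2}$$
This is a version of the needle decomposition of [CM] in which rays may overlap. For compact $B\subset I^+(o)$, (2) gives
$$\Pi_o\{\sigma\cap B\ne\emptyset\}\int_0^{\min_Bf_o}w\,dr\le m(J^+(o)\cap J^-(B)).\tag{3}$$
Hence
$$V_oh:=\int w(f_o)\,d_\sigma h\;d\Pi_o(\sigma)$$
is a Radon measure on $I^+(o)$. It is additive in $h$, and (2) says that $V_of_o=m$. Let $v_oh$ be the density of its absolutely continuous part.

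**Definition.** $M$ is *$(N,\kappa)$-reciprocal* if there are a countable dense set $O\subset M$ and polar flows $(\Pi_o)_{o\in O}$ such that
$$V_of_p=V_pf_o\quad\text{on }I^+(o)\cap I^+(p),\qquad o,p\in O.\tag{R}$$

Call $M$ *tame* if, whenever $o,p\ll y$, the function $f_o-\varepsilon f_p$ is order preserving near $y$ for some $\varepsilon>0$.

### Results

**Theorem A.** Let $M_n$ be smooth globally hyperbolic Lorentzian manifolds, or closed causally convex subsets of such manifolds. Assume that $\dim M_n\le N$, that $\mathrm{Ric}\ge-\kappa^2/N$ on unit timelike vectors, and that $m_n$ is a constant multiple of volume. If $M_n\to M$, then $M$ is infinitesimally Minkowskian. If $M$ is a smooth Finsler spacetime and $m$ has full support, then $M$ is Lorentzian.

**Theorem B.**

1. A spacetime satisfying (MC) is $(N,\kappa)$-reciprocal if it is tame and infinitesimally Minkowskian, or if it is as in Theorem A.
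2. Limits of $(N,\kappa)$-reciprocal spacetimes are $(N,\kappa)$-reciprocal.
3. Reciprocal spacetimes are infinitesimally Minkowskian.

**Theorem C.** There are infinitesimally Minkowskian spacetimes $M_n$, satisfying $\mathsf{TCD}^e_q(0,3)$ for every $q\in(0,1)$, that converge to a spacetime which is not infinitesimally Minkowskian.

The form of TCD used is stated in Section 6. The examples are branching. I do not know whether timelike non-branching can replace tameness in Theorem B(1).

## 3. Polar flows

In the first two lemmas, let $M_n\to M$, $o_n\to o$ and $p_n\to p$. Write $h_n=\tau_n(p_n,\cdot)$ and $h=f_p$.

**Lemma 1.** Suppose rays $\sigma_n$ from $o_n$ converge to a closed set $\sigma$. Then $\sigma$ is a ray from $o$, and $\int\varphi\,d_{\sigma_n}h_n\to\int\varphi\,d_\sigma h$ for $\varphi\in C_c(Z)$.

*Proof.* By (C1) and (C2), $\sigma$ is a totally ordered subset of $M$ with least element $o$. If $x<y$ in $\sigma$ are limits of $x_n,y_n\in\sigma_n$, antisymmetry forces $x_n\le y_n$ eventually. Thus $\tau$ is additive on $\sigma$. By (C3), the segments $\sigma_n\cap J^-(y_n)$ converge in Hausdorff distance to $\sigma\cap J^-(y)$. This set is therefore compact and connected.

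For all but countably many $c\in(h(o),\sup_\sigma h)$, we have $\sigma\cap\{h=c\}=\{y_c\}$. Fix such a $c$, choose $y\in\sigma$ with $h(y)>c$, and take $y_n\in\sigma_n$ tending to $y$. Then $h_n$ eventually crosses $c$ on $\sigma_n$. Any points $z_n\in\sigma_n$ with $h_n(z_n)\to c$ eventually precede $y_n$, so they are bounded and converge to $y_c$.

If $c\notin[h(o),\sup_\sigma h]$, such points $z_n$ have no cluster point. Dominated convergence in $c$ finishes the proof. ∎

Let $F_o\ge0$ be a continuous extension of $f_o$ to $Z$. By (C2), $f_{o_n}-F_o\to0$ uniformly on $B\cap M_n$ for bounded $B$.

**Lemma 2.** Let $\Pi_n$ be measures on rays from $o_n$ such that
$$\limsup_n\Pi_n\{\sigma\text{ meets }B\cap\{f_{o_n}\ge\delta\}\}<\infty$$
for all closed balls $B$ and all $\delta>0$. Along a subsequence, there is a measure $\Pi$ on rays from $o$ with $b>0$ such that
$$\iint\varphi\,d_\sigma h_n\,d\Pi_n\to\iint\varphi\,d_\sigma h\,d\Pi$$
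for all $p_n\to p$ and all $\varphi\in C_c(\{F_o>0\})$.

*Proof.* The closed sets meeting $\{F_o>0\}$ form a locally compact space. Each compact subset of it consists of sets meeting some fixed $B\cap\{F_o>2\delta\}$. So a subsequence of $\Pi_n$ converges vaguely there. By Lemma 1 the limit is concentrated on rays.

The inner integrals are uniformly bounded and vanish outside the compact family of sets meeting $\operatorname{spt}\varphi$. By Lemma 1 they converge along every convergent sequence of rays. The claim follows. ∎

**Proposition 3.** Under (MC), every point $o$ has a polar flow.

*Proof.* Put $f=f_o$ and $\nu=f^{-N}e^{-\kappa f}m$ on $I^+(o)$. Applying (MC) to disjoint thin shells $A\cap\{r\le f\le r'\}$ gives $\nu(A_t)\ge\nu(A)$ for compact $A$.

Fix $t<1$, $\delta>0$ and a closed ball $B$. Let $D=J^-(B)\cap\{f\ge\delta\}$, a compact set. The last inequality is Hall's condition for the closed relation $x\in\{y\}_t$. By Strassen's theorem [St], this relation carries a measure whose $y$-marginal is $\nu|_D$ and whose $x$-marginal is at most $\nu$.

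Disintegrate this measure and discard the mass leaving $D$. We obtain a sub-Markov kernel $P$ with $\nu|_DP\le\nu|_D$. Each step multiplies $f$ by $t$, so $P$ is nilpotent. Hence
$$\nu|_D=\sum_{j\ge0}\beta P^j,\qquad\beta=\nu|_D-\nu|_DP\ge0.$$

Run the chain $y_0\ge y_1\ge\cdots$ with initial measure $\beta$. Join consecutive points, and join $o$ to the last point, by measurably chosen segments. The lengths add up to $f(y_0)$, so the union is a ray $\sigma$. Let $\Pi^t$ be the law of this marked ray divided by $|\log t|$. For $\varphi\in C_c(I^+(o))$ supported in $D$,
$$\int\varphi\,d\nu=\int|\log t|\sum_j\varphi(y_j)\,d\Pi^t.\tag{4}$$

Now let $t\uparrow1$, $\delta\downarrow0$ and $B\uparrow M$. A ray meeting a compact set $B'\subset\{f\ge a\}$, where $a>2\delta$, has at least $\log2/|\log t|-1$ marked points in $J^-(B')\cap\{f\ge a/2\}$. This set has finite $\nu$-measure, so Lemma 2 applies with $M_n=M$.

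The integrand in (4) is a Riemann sum for $\int\varphi(\sigma(r))\,dr/r$. The error tends to zero uniformly over marked rays. Indeed, along any convergent sequence of rays, the proof of Lemma 1 shows that the sum and the integral have the same limit. Thus
$$\int\varphi\,d\nu=\iint\varphi(\sigma(r))\,\frac{dr}r\,d\Pi,$$
which is (2). ∎

### Elementary calculus

The pathwise definition immediately gives the following facts.

- $|d\cdot|$ is positively homogeneous and superadditive.
- $|dh|=|dk|$ a.e. on $\{h=k\}$.
- $|d(h+\delta k)|\downarrow|dh|$ as $\delta\downarrow0$.
- $|df_o|\ge1$ on $I^+(o)$, and $|dh|=\infty$ off $M^+$.

**Lemma 4.** Let $h$ be Borel, locally bounded and causal.

(a) With $T_rh(y)=\sup\{h(x):\tau(x,y)>r\}$, we have
$$\limsup_{r\downarrow0}\frac{h-T_rh}{r}\le|dh|\quad\text{a.e.}$$

(b) If $\Pi_o$ is a polar flow, then $(h\circ\sigma)'(r)\ge|dh|(\sigma(r))$ for a.e. $(\sigma,r)$. In particular, a.e. on $I^+(o)$ we have $|dh|\le v_oh\in L^1_{\rm loc}$ and $|df_o|=1$.

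(c) If $\Pi_o$ is a polar flow, every causal function $k$ is continuous, and satisfies $k(y)=\sup_{x\ll y}k(x)$, at a.e. $y\in I^+(o)$.

*Proof.* (a) If $0<a<|\dot\gamma_t|$, then $\tau(\gamma_{t-\delta},\gamma_t)>a\delta$ for small $\delta$. Hence
$$h(\gamma_t)-h(\gamma_{t-\delta})\ge(h-T_{a\delta}h)(\gamma_t).$$
So the upper limit in (a) is a weak subslope.

(b) Distribute $(\sigma,r)$ by $\Pi_o\otimes dr$, normalized on a subset of $\{\delta<r<b(\sigma)-\delta\}$ of finite positive measure. By (2), the paths $t\mapsto\sigma(r+t\delta)$ form a test plan of speed $\delta$. Exhaust by such subsets.

(c) By (2), a.e. $y$ has the form $\sigma(r)$, where $r$ is a continuity point of the monotone function $k\circ\sigma$. The oscillation of $k$ on the open neighbourhood $I^+(\sigma(r-\delta))\cap I^-(\sigma(r+\delta))$ of $y$ then tends to zero with $\delta$. Also $k(\sigma(r-\delta))\to k(y)$. ∎

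## 4. Proof of Theorem B(1) and B(2)

**B(1).** Choose polar flows by Proposition 3.

In the smooth case, with signature $(+,-,\dots,-)$, rays are timelike geodesics. The function $f_o$ is locally Lipschitz on $I^+(o)$, and $\sigma'=\nabla f_o$ wherever $f_o$ is differentiable. By (2),
$$V_of_p=g(\nabla f_o,\nabla f_p)\,m\quad\text{on }I^+(o)\cap I^+(p),$$
which is symmetric in $o,p$.

In the tame case, let $h=f_o-\varepsilon f_p$ be order preserving on a compact neighbourhood $U\subset I^+(o)\cap I^+(p)$, with $\varepsilon$ rational. Extend it to the causal function $y\mapsto\max\{\min_Uh,\sup_{U\cap J^-(y)}h\}$.

By (1), the function $t\mapsto|d(h+tf_p)|^2-t^2$ has vanishing second differences on $\mathbb Q_{\ge0}$, a.e. on $U$. Therefore
$$|d(h+(\varepsilon+t)f_p)|^2=1+2ta+t^2,\qquad a=\tfrac12|d(f_o+f_p)|^2-1,$$
for rational $t\ge-\varepsilon$. Lemma 4(b) gives $1+t(f_p\circ\sigma)'\ge\sqrt{1+2ta+t^2}$ for small $t$ of both signs. Thus $(f_p\circ\sigma)'=a$.

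Since $\varepsilon\,d_\sigma f_p\le d_\sigma f_o$ in the interior of $U$, there is no singular part. So $V_of_p=am$ there, and $a$ is symmetric in $o,p$. ∎

**B(2).** Choose a countable dense set $O\subset M$. For each $o\in O$ choose $o_n\in O_n$ tending to $o$. By (3), (C1) and (C3), the flows $\Pi_{o_n}$ satisfy the hypothesis of Lemma 2. A diagonal argument gives measures $\Pi_o$ such that
$$\int\varphi\,dV_{o_n}f_{p_n}\to\int\varphi\,dV_of_p\qquad(o,p\in O,\ \varphi\in C_c(\{F_o>0\})).$$
Here we used that $w(f_{o_n})-w(F_o)\to0$ locally uniformly.

Taking $p=o$ gives $V_of_o=m$, so $\Pi_o$ is a polar flow. Taking $\varphi$ supported in $\{F_o>0\}\cap\{F_p>0\}$ passes (R) to the limit. ∎

## 5. Reciprocity implies the parallelogram law

Let $M$ be reciprocal, and let $\mathcal K$ be the cone of locally bounded, lower semicontinuous causal functions. By Levin's theorem [Le], a closed partial order on a locally compact separable metric space admits a continuous strictly increasing function. Fix one, $\theta$.

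### 5.1 The main estimate

**Proposition 5.** Let $o\in O$, $f=f_o$ and $k\in\mathcal K$. Suppose $k-tf$ and $k-\delta\theta$ are causal for some $t,\delta>0$. Put
$$\alpha^+=\frac{|d(k+tf)|-|dk|}{t},\qquad\alpha^-=\frac{|dk|-|d(k-tf)|}{t}.$$
Then, at a.e. $y\in I^+(o)$,
$$|dk|\,\alpha^+\le v_ok\le|dk|\,\alpha^-,\tag{5}$$
$$|dk|(y)=\inf\{v_xk(y):x\in O,\ x\ll y\}.\tag{6}$$

The idea is to replace each level set of $k$ by a thin layer of a distance function. We compute the flux of $\Pi_o$ through these layers twice: directly, and along the rays normal to the layers, using (R).

*Proof.* On $I^+(o)$ we have $t\le|dk|<\infty$. Superadditivity gives $0\le\alpha^+\le\alpha^-\le|dk|/t$.

Fix $\varepsilon\in(0,1/10)$ and $\lambda>0$, and put $\Lambda=(1+\varepsilon)\lambda$. Call a compact set $K\subset I^+(o)$ *good* if:

- $\lambda\le|dk|<\Lambda$ on $K$;
- $k$ is continuous at every point of $K$;
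- the singular part of $V_ok$ gives no mass to $K$;
- for some $r_0>0$, we have $T_rk>k-\Lambda r$ on $K$ for all $r\le r_0$.

By Lemma 4, good sets exhaust $I^+(o)\cap\{\lambda\le|dk|<\Lambda\}$ up to a null set. Compact subsets of good sets are good.

Fix a good $K$, an open set $W$ with $K\subset W\Subset I^+(o)$, and $\chi\in C_c(W)$ with $1_K\le\chi\le1$. Let $0<s\le\min(r_0,1)$. Below, $C$ depends only on $N,\kappa$, and $C_\varepsilon$ also on $\varepsilon$.

**Step 1: layers and cells.** For small $s$ we have:

> (L) If $z\le y$ lie on a ray, $y\in\operatorname{spt}\chi$ and $k(y)-k(z)\le\Lambda s$, then $z\in W$.

Otherwise the ray meets $\partial W$ at a point $z'\le y$ with $\theta(y)-\theta(z')\le\Lambda s/\delta$. But this difference has a positive minimum over the compact set of causal pairs in $\partial W\times\operatorname{spt}\chi$.

By goodness, lower semicontinuity of $k$ and compactness, there is a finite set $P\subset O$ with the following property. For each $y\in K$ and $r\in[s/2,s]$, some $x\in P$ satisfies $f_x(y)>r$ and $k(x)>k(y)-\Lambda r$. Define
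$$u_c=\max\{f_x:x\in P,\ k(x)>c\},\qquad\max\emptyset=0.$$
Then $k>c$ on $\{u_c>0\}$, and
$$u_c(y)>r\quad\text{if }y\in K,\ r\in[s/2,s],\ c\le k(y)-\Lambda r.\tag{7}$$

Enumerate $P$, and partition $\{u_c>0\}$ into cells $D_{c,x}$ according to the first maximizer $x$. If a ray from $x$ contains $y\in D_{c,x}$, then all its earlier points $z\gg x$ lie in $D_{c,x}$. Indeed, $f_{x'}(z)\ge f_x(z)$ implies
$$f_{x'}(y)\ge f_{x'}(z)+\tau(z,y)\ge f_x(y),$$
and strict inequality is preserved.

Put
$$G_{c,x}=D_{c,x}\cap\{k\le c+\Lambda s\}\cap W,\qquad E_c=\{s/2<u_c<s,\ k\le c+\Lambda u_c\}.$$
Together with (L), this proves:

> (S) If a ray from $x$ contains $y\in G_{c,x}\cap\operatorname{spt}\chi$, then its earlier points $z\gg x$ lie in $G_{c,x}$.

Since $c<k\le c+\Lambda s$ on $G_{c,x}$, Fubini's theorem gives, for Borel $A$,
$$\int\sum_xm(G_{c,x}\cap A)\,dc\le\Lambda s\,m(W\cap A).\tag{8}$$
For a family of measures $\mu_x$ on $I^+(x)$, write
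$$\mathcal I(\mu_x)=\frac2s\int\sum_{x\in P}\int_{E_c\cap D_{c,x}}\chi\,d\mu_x\,dc.$$

**Step 2: the flux computed along rays from $o$.** We claim that
$$\int_Kv_ok\,dm\le\liminf_{s\to0}\mathcal I(V_xf)\le\limsup_{s\to0}\mathcal I(V_xf)\le V_ok(W).\tag{9}$$

The Stieltjes measures of two continuous monotone functions agree on the set where the functions agree. By (R), it follows that $V_xf=V_of_x=V_ou_c$ on $D_{c,x}\cap W$. Thus
$$\mathcal I(V_xf)=\iint\Big[\frac2s\int_{s/2}^s\big(\chi\,w(f)1_{E_c}\big)(z_{c,r})\,dr\Big]dc\,d\Pi_o(\sigma).$$
Here $z_{c,r}$ is the first point of $\sigma$ with $u_c=r$, and the integrand is zero if there is none.

Let $y_c=\inf\{y\in\sigma:k(y)>c\}$. If the integrand is nonzero, then $c<k(z_{c,r})\le c+\Lambda s$. So for $c\notin[k(o),\sup_\sigma k]$ the bracket eventually vanishes. For $c\in(k(o),\sup_\sigma k)$, the point $z_{c,r}$ lies between $y_c$ and $y_{c+\Lambda s}$, and hence tends to $y_c$ uniformly in $r$. The upper limit of the bracket is therefore at most $(\chi w(f))(y_c)$. By (3), the brackets are uniformly bounded and supported in a fixed set of finite measure. This proves the upper bound.

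Conversely, suppose $c>k(o)$ and $y_{c+\Lambda r}\in K$. By continuity, $k(y_{c+\Lambda r})=c+\Lambda r$, so (7) gives $u_c(y_{c+\Lambda r})>r$. Since $u_c(o)=0$, the point $z_{c,r}$ exists and precedes $y_{c+\Lambda r}$. It therefore lies in $E_c$.

Consequently the bracket tends to $w(f(y_c))$ at every Lebesgue density point belonging to $\{c:y_c\in K\}$. Fatou's lemma gives the lower bound in (9).

**Step 3: the density of the layers.** For a function $a\ge0$ we have $\mathcal I(am)=\int a\,\omega\,dm$, where
$$\omega(y)=\frac2s\chi(y)\,|\{c:y\in E_c\}|\le2\Lambda1_W(y).$$
We claim that
$$|\omega-\lambda|\le7\varepsilon\lambda\quad\text{on }K,\text{ outside a set of measure at most }C_\varepsilon m(W\setminus K).\tag{10}$$

For $r\in\{s/2,s\}$, let $B_r$ be the set of $y\in K$ for which some $x\in P$ has $f_x(y)\ge r$ and $k(x)>k(y)-(1-3\varepsilon)\lambda r$.

Let $y\in K\setminus(B_{s/2}\cup B_s)$. By (7), the condition $s/2<u_c(y)<s$ already implies $y\in E_c$. The set of such $c$ contains
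$$[\,k(y)-(1-3\varepsilon)\lambda s,\ k(y)-\Lambda s/2\,]$$
and is contained in
$$[\,k(y)-\Lambda s,\ k(y)-(1-3\varepsilon)\lambda s/2\,].$$
So $(1-7\varepsilon)\lambda\le\omega(y)\le(1+5\varepsilon)\lambda$.

It remains to bound $m(B_r)$. Set
$$B_{r,c}=K\cap\{u_c\ge r,\ k<c+(1-2\varepsilon)\lambda r\}.$$
Each point of $B_r$ lies in $B_{r,c}$ for an interval of values $c$ of length $\varepsilon\lambda r$.

Take a ray $\sigma$ from $x$ satisfying Lemma 4(b), and suppose $\sigma(\rho)\in B_{r,c}\cap D_{c,x}$. Then $\rho\ge r$. For $\rho'\in(\rho-(1-\varepsilon)r,\rho)$, we have $\sigma(\rho')\in G_{c,x}$ by (S), and $w(\rho)\le C_\varepsilon w(\rho')$.

In $K$, the function $k\circ\sigma$ increases at rate at least $\lambda$. Its total increase up to $\rho$ is less than $(1-2\varepsilon)\lambda r$. So $\sigma(\rho')\notin K$ for a set of these $\rho'$ of length at least $\varepsilon r$. Fubini's theorem and (2) yield
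$$m(B_{r,c}\cap D_{c,x})\le C_\varepsilon m(G_{c,x}\setminus K).$$
Sum in $x$, integrate in $c$ and use (8). This gives $m(B_r)\le C_\varepsilon m(W\setminus K)$, proving (10).

**Step 4: the normal rays nearly realize $|dk|$.** For a ray $\sigma$ from $x$, define the excess
$$e_\sigma=(d_\sigma k)^{\rm na}-|dk|\,d_\sigma f_x,\qquad\mathcal E_x=\int w(f_x)\,e_\sigma\,d\Pi_x,$$
where "na" denotes the nonatomic part. By Lemma 4(b), $e_\sigma\ge0$ for a.e. $\sigma$. Apply the same lemma to $k\pm tf$. Since $f$ is continuous, we obtain
$$\alpha^+m-\mathcal E_x/t\le V_xf\le\alpha^-m+\mathcal E_x/t\quad\text{on }I^+(x).\tag{11}$$
The atoms of $d_\sigma k$ lie in the discontinuity set of $k$, which is $m$-null in $I^+(x)$. Hence also
$$\mathcal E_x\ge(v_xk-|dk|)m.\tag{12}$$

Suppose $\sigma$ contains a point $y\in E_c\cap D_{c,x}\cap\operatorname{spt}\chi$, and put $r=f_x(y)\in(s/2,s)$. Then $k(y)-k(x)\le\Lambda r$. By (S),
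$$e_\sigma([x,y])\le\Lambda r-\lambda|\{\rho<r:\sigma(\rho)\in K\}|\le2\varepsilon\lambda s+\lambda|\{\rho\in(\varepsilon s,s):\sigma(\rho)\in G_{c,x}\setminus K\}|.$$
Moreover $\sigma(\rho)\in G_{c,x}$ for all $\rho\in(s/4,s/2)$. So, whether or not such a $y$ exists,
$$\begin{aligned}e_\sigma(E_c\cap D_{c,x}\cap\operatorname{spt}\chi)\le{}&8\varepsilon\lambda\,|\{\rho\in(s/4,s):\sigma(\rho)\in G_{c,x}\}|\\&+\lambda\,|\{\rho\in(\varepsilon s,s):\sigma(\rho)\in G_{c,x}\setminus K\}|.\end{aligned}$$
Multiply by $w(s)$, which is at most $Cw(s/4)$ and at most $C_\varepsilon w(\varepsilon s)$. Integrating and using (2) and (8) gives
$$\mathcal I(\mathcal E_x)\le C\varepsilon\lambda^2m(W)+C_\varepsilon\lambda^2m(W\setminus K).\tag{13}$$

**Step 5: conclusion.** Apply $\mathcal I$ to (11), and use (9), (10) and (13). Let $s\to0$, and then let $W$ shrink to $K$. The functions $\alpha^\pm$ are bounded on $K$ and locally integrable, and $V_ok(W)\to\int_Kv_ok\,dm$. We obtain
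$$(1-7\varepsilon)\lambda\int_K\alpha^+dm-\frac{C\varepsilon\lambda^2}{t}m(K)\le\int_Kv_ok\,dm\le(1+7\varepsilon)\lambda\int_K\alpha^-dm+\frac{C\varepsilon\lambda^2}{t}m(K).$$

Next put $a=\min\{1,\inf_xv_xk-|dk|\}\ge0$, with the infimum as in (6). In the same way, (12) gives
$$(1-7\varepsilon)\int_Ka\,dm\le C\varepsilon\lambda\,m(K).$$

These inequalities hold for every good $K$. Their pointwise versions therefore hold a.e. on $I^+(o)\cap\{\lambda\le|dk|<\Lambda\}$. Take $\lambda=(1+\varepsilon)^j$ for $j\in\mathbb Z$, and let $\varepsilon\to0$. This proves (5) and (6). ∎

**Corollary 6.** For every $k\in\mathcal K$ and $o\in O$, formula (6) holds a.e. on $I^+(o)$, and so does
$$|d(k+tf_o)|^2=|dk|^2+2t\,v_ok+t^2\qquad(t\in\mathbb Q_{\ge0}).\tag{14}$$

*Proof.* Put $n(t)=|d(k+\delta\theta+tf_o)|$ and $v=v_o(k+\delta\theta)$. For rational $0<t<t'\le2t$, (5) gives
$$\frac{v+t'}{n(t')}\le\frac{n(t')-n(t)}{t'-t}\le\frac{v+t}{n(t)}.$$
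Thus, at a.e. point, $n$ extends to a $C^1$ function on $(0,\infty)$ with $nn'=v+t$. Integrate from $0$ and let $\delta\downarrow0$ to get (14).

For (6), note that
$$|dk|\le\inf_xv_xk\le\inf_xv_x(k+\delta\theta+\delta f_o)=|d(k+\delta\theta+\delta f_o)|\downarrow|dk|.\qquad∎$$

### 5.2 Proof of Theorem B(3)

Off $M^+$, both sides of (1) are infinite. So it suffices to work on $I^+(o)$ for $o\in O$. By truncation and locality, we may assume that $h,g$ are bounded. By Lemma 4(c), we may replace $h$ by $y\mapsto\max\{\inf h,\sup_{x\ll y}h(x)\}$, and likewise $g$. Thus we may assume $h,g\in\mathcal K$.

Let $\mathcal C$ be the countable set of nonnegative rational combinations of $h$, $g$ and the $f_x$ with $x\in O$. Fix $y\in I^+(o)$ at which all the preceding a.e. relations hold for members of $\mathcal C$. All functions below are evaluated at $y$.

Let $E$ be the real vector space with basis $\{e_x:x\in O,\ x\ll y\}$, and set
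$$\langle e_x,e_{x'}\rangle=v_xf_{x'}.$$
By (R) this bilinear form is symmetric, and $\langle e_x,e_x\rangle=1$.

Take $k\in\mathcal C$ with $n=|dk|>0$. Extend the form to $\mathbb Re\oplus E$ by $\langle e,e\rangle=n^2$ and $\langle e,e_x\rangle=v_xk$. Iterating (14) gives
$$\Big|d\Big(ak+\sum a_xf_x\Big)\Big|^2=\langle z,z\rangle,\qquad z=ae+\sum a_xe_x,$$
for nonnegative rational coefficients.

By superadditivity, $\sqrt{\langle z,z\rangle}$ is concave on each finite-dimensional positive orthant. Its Hessian at an interior point $z$ shows that the form is negative semidefinite on $z^\perp$. So the form has positive index one. Consequently, for every $z$ with $\langle z,z\rangle=1$,
$$\|\xi\|_z^2=2\langle\xi,z\rangle^2-\langle\xi,\xi\rangle$$
defines a Hilbert seminorm with $|\langle\xi,\xi'\rangle|\le\|\xi\|_z\|\xi'\|_z$. This inequality makes all these seminorms equivalent.

By (6), choose $x_j$ with $v_{x_j}k\to n$. Then
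$$\|e-ne_{x_j}\|_{e/n}^2=2(v_{x_j}k-n)^2+2n(v_{x_j}k-n)\to0.$$
Let $H$ be the Hilbert completion of $(E,\|\cdot\|_{e_o})$ modulo vectors of seminorm zero. It does not depend on $k$. The form extends to a nondegenerate form on $H=\mathbb Re_o\oplus e_o^\perp$. The vectors $ne_{x_j}$ converge in $H$ to some $\xi_k$ with
$$\langle\xi_k,e_x\rangle=v_xk\quad\text{for all }x,\qquad\langle\xi_k,\xi_k\rangle=|dk|^2.$$

The first identity determines $\xi_k$, so $k\mapsto\xi_k$ is additive. The second then gives (1) for the pair $h+\delta f_o$, $g+\delta f_o$, for rational $\delta>0$. Let $\delta\downarrow0$. ∎

### 5.3 Proof of Theorem A

The $M_n$ satisfy (MC), which passes to closed causally convex subsets. By Theorem B, $M$ is reciprocal and infinitesimally Minkowskian.

Suppose $M$ is a smooth Finsler spacetime as in [BO], and put $L(v)=|v|^2/2$ on the future cone. Rays are then timelike geodesics. If a short timelike geodesic from $o$ arrives at $y$ with unit velocity $v$, then $\tau$ is smooth near $(o,y)$ and $df_o=dL_v$ at $y$.

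By (R), density of $O$ and continuity, $dL_v(v')=dL_{v'}(v)$ for all unit future timelike $v,v'\in T_yM$. By homogeneity this holds on the whole open future cone. Thus $v\mapsto dL_v$ is linear there, and $L$ is quadratic. ∎

## 6. Proof of Theorem C

On the dual of $\mathbb R^3$, consider the quadratic form
$$Q(\zeta)=(\zeta_1+\zeta_2+\zeta_3)^2-\tfrac1{10}(\zeta_1^2+\zeta_2^2+\zeta_3^2).$$
It has signature $(+,-,-)$, and $\sqrt Q$ is concave on $\mathbb R^3_+$. For $v\in\mathbb R_+^3$ define
$$|v|=\inf\{\zeta\cdot v:\zeta\in\mathbb R^3_+,\ Q(\zeta)=1\}.$$
This function is continuous, concave and positively homogeneous, with
$$\min_iv_i\le|v|\le\sqrt{10/9}\,\min_iv_i.\tag{15}$$
By convex duality, $\inf_{|v|=1}\zeta\cdot v=\sqrt{Q(\zeta)}$ for $\zeta\in\mathbb R^3_+$.

Give $\mathbb R^3$ the product order and set $\tau(x,y)=|y-x|$ for $x\le y$. Let
$$M_n=\{-1/n\le x_3-(x_1+x_2)/3\le1/n\},\qquad M=\{x_3=(x_1+x_2)/3\},$$
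with $m_n=\frac n2\mathcal L^3|_{M_n}$ and $m=dx_1dx_2$. These convex sets are spacetimes, and $M_n\to M$. They even embed isometrically in one spacetime, as in the convergence of [CM].

**Each $M_n$ is infinitesimally Minkowskian.** A causal function $h$ is coordinatewise monotone, hence differentiable a.e. [CC], with $\nabla h\in\mathbb R_+^3$. The chain rule along test plans gives $|dh|\ge\sqrt{Q(\nabla h)}$. Translating small balls in a countable dense set of directions gives the reverse inequality. So $|dh|^2=Q(\nabla h)$, and (1) holds.

**The limit is not.** For a linear causal function $h$ on $M$, the same argument gives
$$|dh|=\inf\{h(v):v\in M,\ |v|\ge1\}.$$
The region $\{v\in M:\min_iv_i\ge1\}$ has vertices $(v_1,v_2)=(1,2)$ and $(2,1)$. On it, the functions $x_1$, $x_2$, $x_1+x_2$, $2x_1+x_2$ have minima $1,1,3,4$. By (15),
$$2|d(x_1+x_2)|^2+2|dx_1|^2\ge\tfrac9{10}\cdot20>17\ge|dx_2|^2+|d(2x_1+x_2)|^2.$$

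**Each $M_n$ satisfies $\mathsf{TCD}_q^e(0,3)$.** We mean the following. Let $\mu_0,\mu_1$ be compactly supported probability measures of finite entropy. Suppose some causal coupling $\pi'$ maximizing $\int\tau^q$ is concentrated on $\{\tau>0\}$. Then there is such a coupling $\pi$ whose interpolation $\mu_t=((1-t)x+ty)_\#\pi$ satisfies
$$e^{-\mathrm{Ent}(\mu_t)/3}\ge(1-t)e^{-\mathrm{Ent}(\mu_0)/3}+te^{-\mathrm{Ent}(\mu_1)/3}.\tag{16}$$

For a smooth uniformly convex cost of $y-x$, inequality (16) for the optimal coupling is classical. The differential of the optimal map has nonnegative eigenvalues, so the cube root of the Jacobian of the interpolation is concave in $t$ [AGS1, Theorem 6.2.7 and §9.3]. We approximate, as is done for normed spaces in [Vi].

The cost $c(v)=-|v|^q$, extended by $+\infty$ outside $\mathbb R_+^3$, is convex and lower semicontinuous. Its Moreau envelopes increase to $c$. Choose a smooth uniformly convex $c_j$ within $1/j$ of the $j$-th envelope on the compact set of displacements. Any weak limit $\pi$ of $c_j$-optimal couplings is $c$-optimal. It satisfies (16) by lower semicontinuity of the entropy.

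It remains to show that $\pi$ is concentrated on $\{\tau>0\}$. The optimal coupling $(\pi+\pi')/2$ is concentrated on a $c$-cyclically monotone set $\Gamma$ of causal pairs. Suppose $\pi$ charges null pairs. Then, for some $\eta>0$, a set of points $x$ of positive Lebesgue measure has both a null partner and a partner with $\tau\ge\eta$ in $\Gamma$.

This set contains points $x$ and $x-\delta(1,1,1)$ with $\delta>0$ arbitrarily small. Exchange the null partner of the first with the timelike partner of the second. One term of $\sum\tau^q$ gains at least $\delta^q$, while the other loses $O(\delta)$. Since $q<1$, this contradicts cyclical monotonicity. ∎
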